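\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Well-Ordering Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\U{\mathcal U}
\def\cl{\textnormal{cl}}
\def\scl{\textnormal{scl}}
\def\st{\textnormal{st}}
\newcommand{\jt}[2]{\langle #1\,|\,#2\rangle}

\begin{document}

\title[Scl is well-ordered in cubulated hyperbolic groups]{Stable commutator length is well-ordered in cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a word-hyperbolic group acting geometrically on a CAT(0) cube complex, for instance the fundamental group of a closed hyperbolic $3$-manifold. We prove that the values of stable commutator length on $G$ form a well-ordered set. We also prove that a single exponent $n$ makes $\cl(g^n)/n$ as close as we like to $\scl(g)$, simultaneously for all $g$ with $\scl(g)\le C$.

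Both facts come from a finiteness theorem: in a subgroup of finite index, the inequality $\scl(g)\le C$ is equivalent to the solvability of one of finitely many systems of equations.
\end{abstract}

\maketitle

\section{Introduction}

Stable commutator length measures how efficiently a loop can be bounded by a surface that may wrap around it many times. The set of its finite values on a group is the \emph{spectrum} of the group. Calegari \cite{Cal} proved that the spectrum of a free group is rational, by reducing each value to a linear program. He remarked on how seldom the spectrum is understood, and asked what happens in $3$-manifold groups.

This paper concerns the shape of the spectrum as a whole. Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups include virtually free groups, hyperbolic surface groups, and the fundamental groups of all closed hyperbolic $3$-manifolds \cite{KM,BW}. For these groups we prove three things.

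\begin{enumerate}
\item The spectrum is well-ordered. In particular it is nowhere dense, and it has a gap immediately above every real number.
\item The stabilization in the definition of $\scl$ is uniform on each set where $\scl$ is bounded.
\item After passing to finite index, finitely many systems of equations account for all the elements with $\scl\le C$.
\end{enumerate}

Here is some context for each statement.

\medskip

Write $\cl(g)$ for the least number of commutators whose product is $g$, and $\scl(g)=\inf_n\cl(g^n)/n$. Duncan and Howie \cite{DH} showed that the least positive value in a free group is $1/2$, and Calegari and Fujiwara \cite{CF} found a gap above $0$ in every hyperbolic group. Higher up the spectrum is complicated. Already in free groups it has accumulation points and meets every class in $\Q/\Z$ \cite{Sails}, and experiments suggested that it might be dense in intervals; see \cite{CW} and \cite[Problem 18.41]{Kou}. Our theorem shows that in all the groups above it resembles instead the set of volumes of hyperbolic $3$-manifolds \cite{Thu}: values accumulate only from below. The proof does not use rationality, extremal surfaces, or any means of computing a single value.

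\medskip

The surfaces produced by linear programming in a free group have degrees that depend on the length of the word. The second statement says that, up to a small error, a surface of bounded degree and genus will do, however long the word is.

\medskip

The third statement implies the other two. Given elements $g_i$ with $\scl(g_i)\to s$, we build one finitely presented group, and one element with $\scl\le s$, that maps to infinitely many of the $g_i$. This plan is modeled on the J{\o}rgensen--Thurston theorem and on the work of Fujiwara and Sela \cite{FS} on growth rates. Its closest antecedent for $\scl$ is Calegari's surgery theorem \cite{Sails}, which treats words in a free group whose exponents vary along a line. In general the surfaces bounding the $g_i$ have unbounded degree, so they satisfy no fixed system of equations, and most of our work goes into this difficulty.

\medskip

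Section~\ref{s:back} fixes terminology. Section~\ref{s:words} uses stable cylinders \cite{RS,LS} to replace group elements by words. Section~\ref{s:rank} defines the \emph{rank} of an element, and uses a theorem of Kielak \cite{Kie} to show that reducing to least rank preserves $\scl$. Section~\ref{s:bound} bounds the rank in terms of $\scl$. In \S\ref{s:tight} this lets us pass to words with few subwords, whose surfaces can be cut apart according to scale. Section~\ref{s:proof} reassembles the pieces and proves the following.

\begin{mainthm}
Let $G$ be a cubulated hyperbolic group.
\begin{enumerate}
\item The finite values of $\scl$ on $G$ form a well-ordered subset of $\R$.
\item For all $C,\epsilon>0$ there is $n$ such that $\cl(g^n)/n\le\scl(g)+\epsilon$ for every $g\in G$ with $\scl(g)\le C$.
\item Some subgroup $G_0$ of finite index has the following property. For each $C$ there are finitely many finitely presented groups $L_i$ and elements $g_i\in L_i$, with $\scl(g_i)\le C$, such that every $g\in G_0$ with $\scl_{G_0}(g)\le C$ is the image of some $g_i$ under a homomorphism $L_i\to G_0$.
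\end{enumerate}
\end{mainthm}

\section{Background}\label{s:back}

\subsection{Stable commutator length}

We use two standard descriptions of $\scl$; see \cite{Bav}, \cite[\S2]{Cal} and \cite[Chapter 2]{Book}. First, $\scl(g)$ is the infimum of $-\chi^-(S)/2N$ over compact oriented surfaces whose boundary components wrap positively around $g$, with total degree $N$. Here $\chi^-$ is Euler characteristic with spheres and discs omitted. Second, if $\scl(g)<\infty$ then
\begin{equation}\label{e:fill}
4\,\scl(g)=\lim_{n\to\infty}\frac1n\sup_\phi \phi(g^n),
\end{equation}
where $\phi$ runs over real functions on the group with $|\delta\phi|\le1$, and $\delta\phi(g,h)=\phi(g)+\phi(h)-\phi(gh)$.

\begin{lemma}\label{l:index}
Let $G_0$ be normal of index $m$ in $G$, with coset representatives $h_i$. For $g\in G$ of infinite order put $g_i=h_ig^mh_i^{-1}$ and
\[ w=g_1\cdot t_2g_2t_2^{-1}\cdots t_mg_mt_m^{-1}\in G_0*\langle t_2,\dots,t_m\rangle .\]
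Then $\scl(w)=m^2\scl_G(g)+(m-1)/2$. A surface of degree $N$ for $w$ yields one of degree $m^2N$ for $g$, with $-\chi^-$ smaller by at least $(m-1)N$.
\end{lemma}

\begin{proof}
Take the preimage of the midpoints of the $t_i$. Compress its closed curves and cut along its $(m-1)N$ arcs. This gives a surface of degree $N$ for the chain $\sum g_i$. Conversely, $(m-1)N$ bands turn a surface for the chain into one for $w$. Finally $\scl_{G_0}(\sum g_i)=m\,\scl_G(g^m)$ by the finite index formula \cite[\S3.5]{Cal}.
\end{proof}

\subsection{Ultrapowers and cuts}

Our words have features at arbitrarily many scales, and ultrapowers are a convenient way to keep track of them. Fix a nonprincipal ultrafilter on $\N$. An \emph{internal} object is a sequence of ordinary objects modulo the ultrafilter, and a \emph{standard} object is a constant sequence. Statements about ordinary objects apply termwise to internal ones. A number is \emph{limited} if it is bounded by a standard number, and then $\st$ denotes its ultralimit. We write $x\approx y$ if $x-y$ is infinitesimal, and $x=O(y)$ if $x/y$ is limited. ``Finite'' always means of standard finite size.

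A \emph{cut} is a nonempty proper initial segment $\Lambda$ of the positive internal integers that is closed under addition. When a cut is fixed, numbers bounded by a member of $\Lambda$ are \emph{short}, and larger numbers are \emph{long}. The ratio of a short number to a long one is infinitesimal. \emph{Near $\Lambda$} means ``for all sufficiently small long values''. A cut is never an internal set, which has two consequences.

\begin{itemize}
\item[(O1)] An internal set of long integers has a long minimum, and an internal set of short integers has a short maximum. An internal property of all short integers also holds near $\Lambda$.
\item[(O2)] Let $t$ be an internal function on a weighted set of limited total weight, and let $\theta>0$ be standard. Then there are a short $\beta$ and a long $\tau$ such that $\{\beta<t<\tau\}$ has weight less than $\theta$.
\end{itemize}
Indeed, if (O2) failed, a suitable sublevel set of the distribution function of $t$ would equal $\Lambda$.

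\subsection{Counting functions}

For words $x$ and $u\neq\emptyset$, let $[x](u)$ be the number of occurrences of $u$ in $x$. Let $[x^\circ](u)$ be the number of occurrences per period in $\cdots xxx\cdots$. For a function $\psi$ on words put $\|\psi\|_n=\sum_{|u|=n}|\psi(u)|$. An identity holds \emph{up to length $n$} if it holds on all words of length at most $n$. We call $\psi$ a \emph{current} up to length $n$ if
\[ \psi(u)=\sum_a\psi(au)=\sum_a\psi(ua)\qquad\text{for }|u|<n, \]
where $a$ runs over the letters. For a current, $\|\psi\|_m$ is nondecreasing in $m$. We often use the Fine--Wilf theorem: a word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.

\begin{lemma}\label{l:current}
Let $\psi$ be an integer-valued current up to some long length, with $\|\psi\|_n\le n/100$ near $\Lambda$. Then up to some long length $\psi=\sum n_v[v^\circ]$, where the $n_v$ are integers and $\sum|n_v||v|$ is short.
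\end{lemma}

\begin{proof}
Take $n$ near $\Lambda$. View the words of length $n$ as edges of a graph whose vertices are the words of length $n-1$. Then $\psi$ is an integral $1$-cycle, so it is a sum of closed edge paths of length at most $n/100$. Delete $\lfloor n/4\rfloor$ letters from both ends of every word. Each closed path becomes a window moving back and forth along a single word, and its net displacement, if nonzero, is a period of the window. So up to length $n/2$ we have $\psi=\sum n_v[v^\circ]$, where the $v$ are distinct cyclic words, not proper powers, of length at most $n/100$. By Fine--Wilf, $\|\psi\|_m=\sum|n_v||v|$ whenever $2\max|v|\le m\le n/2$. Taking $m=2\max|v|$ shows that every $v$ is short. The sum is then at most $m/100$ for all $m$ near $\Lambda$, so it is short.
\end{proof}

\subsection{Rays and lines}\label{s:rays}

Fix a cut. A \emph{ray} is a long word, two such words being identified if they have a long common suffix. Two rays have the same \emph{tail} if they become equal after deleting short suffixes. A tail is \emph{periodic} if it contains a ray with a short period, and we always represent it by such a ray. In any other tail, deleting suffixes of different lengths from a ray gives different rays.

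A \emph{line} is a word with a base point, long on both sides. Two lines are identified if, after a short move of the base point, they agree for a long distance on both sides. A line has a left tail and, symmetrically, a right tail.

Finitely many distinct lines with the same left tail can be drawn as the branches of a tree, in such a way that \emph{the rays ending at distinct branch points are distinct}. To do this, align the lines along a common ray. If the tail is periodic, also shift by whole periods, so that each nonperiodic line leaves the periodic pattern within one period of the end of that ray.

\section{Words and fatgraphs}\label{s:words}

We may assume that $G$ is infinite. By Agol \cite{Agol} and Haglund--Wise \cite{HW}, a subgroup of finite index embeds in a right-angled Artin group. In particular $G$ is residually finite. We also need the following theorem, which settles a question of Rips and Sela \cite{RS} for these groups.

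\begin{theorem}[Lazarovich--Sageev \cite{LS}]\label{t:cyl}
A cubulated hyperbolic group has globally stable cylinders. That is, it acts geometrically on a hyperbolic graph $X$, and there are a constant $R$ and equivariant sets of vertices $C(x,y)=C(y,x)$ with these properties. The set $C(x,y)$ is within Hausdorff distance $R$ of every geodesic from $x$ to $y$. Inside the ball about $x$ whose radius is the Gromov product $(y\cdot z)_x$, the sets $C(x,y)$ and $C(x,z)$ differ in a bounded number of vertices.
\end{theorem}

For a finitely presented group $B$, write $B_r=B*\langle t_1,\dots,t_r\rangle$. Let $\Phi_r$ be the free group on the generators of $B_r$. Let $|w|$ be the least word length in the conjugacy class of $w\in B_r$.

Regard a cyclically reduced word $W$ as a labeled circle. A \emph{filling} of $W$ of degree $N$ consists of an $N$-fold cover of $W$, some circles labeled by relators of $B$ or their inverses, and a pairing of each letter on these circles with an inverse letter. Gluing in rectangles and polygons as in \cite{Cal} gives a surface $S$. It retracts to a fatgraph $Y$, whose bivalent vertices we suppress. Each edge of $Y$ has two \emph{sides} on $\partial S$, labeled by inverse words, and sides meet at \emph{corners}. Capping the relator circles with discs gives a surface $\hat S$, which we require to have no closed components. Every object in a filling is counted with \emph{weight} $1/N$.

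\begin{lemma}\label{l:base}
There are a normal subgroup $G_0$ of finite index in $G$, a finite presentation of a group $B=G_0*(\text{free group})$ that embeds in a right-angled Artin group, and a constant $K$, such that the following holds for all $r$. Every $w\in B_r$ with $|w|>K$ is represented by a cyclic word $W$ whose lifts to the Cayley graph are embedded $K$-quasigeodesics. If $\scl(w)<C$, then $W$ has a filling with $-\chi(\hat S)<2CN$ and at most $K(C+1)N$ relator circles.
\end{lemma}

\begin{proof}
This is a variant of the canonical representatives of \cite{RS}. Take $D$ large compared with $R$ and the hyperbolicity constant. Choose $G_0$ inside a right-angled Artin group, so that its nontrivial elements move every vertex of $X$ by more than $10D$. Order the $G_0$-orbits of vertices. Given $x,y$, start with $\{x,y\}$ and go through the orbits in order, each time adding those vertices of $C(x,y)$ that are farther than $D$ from all points already chosen. Ordered along a geodesic, the chosen points form an embedded quasigeodesic in the graph $X'$ that joins vertices at distance at most $3D$.

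These paths are equivariant and reversible. Whether a vertex is chosen depends only on what $C(x,y)$, $x$ and $y$ look like in a ball of bounded radius about it. By Theorem~\ref{t:cyl}, the three paths around a triangle coincide in pairs except along boundedly many edges. So they bound a diagram of bounded area.

Make $X'$ simply connected by adding $2$-cells, freely permuted by $G_0$, along its loops of bounded length. Divide by $G_0$ and identify all vertices. The result is a presentation complex for $B$. The Cayley graph of $B_r$ is a tree-like union of copies of $X'$ and single edges. Concatenating the chosen paths gives paths with the same properties, with constants independent of $r$.

Let $W$ label the path of a shortest conjugate of $w$. If $|w|$ is large, $W$ lifts to a uniform quasigeodesic, which can meet itself only near the places where periods join. Remove these loops, at the cost of boundedly many relators. Now triangulate a surface $S_0$ for $w$ with $N$ vertices, all on the boundary, and $N-2\chi(S_0)$ triangles. Fill each triangle by a diagram of bounded area and remove the relator discs. What is left maps to a rose. After compressions it is a fatgraph surface, by \cite{Culler} (see also \cite[\S3.2]{Cal}). Discard the components that do not meet $W$.
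\end{proof}

We fix $B$ from now on. When $w$ is internal and $\scl(w)$ is limited, we use a filling with $-\chi(\hat S)/2N\approx\scl(w)$. Its relator circles have limited total weight, and hence so do the edges of $Y$.

\section{Rank}\label{s:rank}

All homomorphisms $B_k\to B_r$ are understood to be the identity on $B$.

\begin{definition}
Let $w\in B_r$ have finite $\scl$. A \emph{preimage} of $w$ is an element of some $B_k$ that has finite $\scl$ and is sent to a conjugate of $w$ by a homomorphism. The \emph{rank} of $w$ is the least possible $k$.
\end{definition}

Put $E=B_r$, and let $T$ be its Bass--Serre tree. The vertices of $T$ are the cosets $pB$, and there is an edge from $pB$ to $pt_iB$ for each $p\in E$ and each $i$. A \emph{carrier} is a subgroup $L\supset B$, together with an $L$-invariant subtree that contains the base vertex and has finite quotient $\Theta$. Call a vertex of $\Theta$ \emph{free} if its group is trivial. We require free vertices to have valence at least $2$. The \emph{complexity} of the carrier is the number of edges of $\Theta$ minus the number of free vertices.

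\begin{lemma}\label{l:carrier}
If $L$ is a carrier of complexity $d$, the inclusion $L\to E$ factors through a map $L\to B_d$ that does not increase $|\cdot|$.
\end{lemma}

\begin{proof}
Choose a forest in $\Theta$ that joins each free vertex to exactly one nonfree vertex. It omits exactly $d$ edges. In the cover of the presentation complex belonging to $L$, take the part lying over $\Theta$. The pieces over the free vertices and the forest are simply connected; collapse them. Give each of the $d$ remaining edges a letter of its own, and keep the labels over the nonfree vertices. This procedure only erases or renames letters in a shortest cyclic word.
\end{proof}

\begin{proposition}\label{p:isom}
The image of a homomorphism $f:B_k\to E$ lies in a carrier of complexity at most $k$. If it lies in no carrier of smaller complexity, then $f$ preserves finite values of $\scl$. In particular, a preimage of $w$ with least $k$ has the same $\scl$ as $w$.
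\end{proposition}

Step 3 below is an analog for $B*F$ of a theorem of Jaikin-Zapirain on subgroups of free groups \cite{Jai}; see also \cite{JKS}. The conclusion is in the spirit of the isometry conjecture of \cite{CW}.

The group $E$ embeds in a right-angled Artin group. So it is virtually RFRS \cite{Agol08}, and $\Q E$ embeds in the Linnell skew field $\D(E)$. We use the following case of \cite[Theorem 5.2]{Kie}.

\begin{theorem}[Kielak]\label{t:kielak}
Let $J$ be a square matrix over $\Q E$ that is invertible over $\D(E)$. Then there are a subgroup $E_1$ of finite index and a surjection $\xi:E_1\to\Z$ such that $J$, viewed as a matrix over $\Q E_1$, is invertible over the Novikov ring of $\xi$.
\end{theorem}

Put $E_0=\ker\xi$. Recall from \cite{Kie} that $\D(E)$ is the sum of the translates of $\D(E_1)$ by coset representatives, and that $\D(E_1)$ is the Ore localization of a skew Laurent polynomial ring over $\D(E_0)$. Both $\D(E_1)$ and the Novikov ring lie in the corresponding skew field of Laurent series, so the two inverses of $J$ agree.

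\begin{proof}[Proof of Proposition~\ref{p:isom}]
Let $s_1,\dots,s_k$ be the free letters of $B_k$. Let $[p,q]\in C_1(T;\Q)$ be the path from $pB$ to $qB$. The paths $[1,f(s_j)]$ span a subspace $V_0$ of $\D(E)\otimes_{\Q E}C_1(T)$, of some dimension $d\le k$. Choose $d$ of the $f(s_j)$ and $r-d$ of the $t_i$ whose paths form a basis of the whole space. Let $T'$ be the graph on the vertices of $T$ defined by these $r$ elements in place of $t_1,\dots,t_r$. Its edges are \emph{$s$-edges} and \emph{$t$-edges}. Apply Theorem~\ref{t:kielak} to the natural map $J:C_1(T')\to C_1(T)$.

\emph{Step 1: bridges.} Extend $\xi$ to an $E_1$-equivariant height function on $E$, and so on the edges of $T$ and $T'$. Then $J$ is a bijection on chains that have only finitely many terms above each height. For some $c$, neither $J$ nor $J^{-1}$ raises heights by more than $c$. Let $\G_n$ be the union of $T'$ and the edges of $T$ of height at most $n$.

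The graph $\G_n$ is connected. Indeed, for an edge $e$ of $T$, a finite truncation $x$ of $J^{-1}e$ has $Jx-e$ supported at heights at most $n$. Next, if $x+y$ is a finite cycle in $\G_n$, with $x$ in $T'$ and $y$ in $T$, then $x=-J^{-1}y$ has height at most $n+c$. So every edge of $T'$ above height $n+c$ separates $\G_n$.

\emph{Step 2: the case $d=k$.} Blow up each vertex $pB$ of $\G_0$ to the Cayley graph of $B$, obtaining a graph on $E$. Label each $s$-edge above height $c$ by its letter $s_j$. Label every other edge by its image under the retraction $E\to B$ that kills the $t_i$. Since the high $s$-edges separate, closed paths have trivial label. So the label $\rho(p,q)\in B_k$ of a path from $p$ to $q$ is well defined and $E_0$-invariant. For fixed $g\in B_k$ we have $\rho(p,pf(g))=g$ for all high enough $p$.

The finite subsets of $E_0\backslash E$ with heights in $[n,2n]$ are F{\o}lner sets for right multiplication by $E$. Take a limit of their uniform averages. Given $\phi:B_k\to\R$ with $|\delta\phi|\le1$, let $\beta(g,h)$ be the resulting mean over $p$ of
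\[\delta\phi\bigl(\rho(p,pg),\rho(pg,pgh)\bigr).\]
This is a $2$-cocycle on $E$ with $|\beta|\le1$ and $f^*\beta=\delta\phi$. It is exact on $B$, and $H^2(E;\R)=H^2(B;\R)$, so $\beta=\delta\phi'$ for some $\phi'$. Then $f^*\phi'-\phi$ is a homomorphism, which vanishes on elements of finite $\scl$. By \eqref{e:fill}, $f$ does not decrease their $\scl$.

\emph{Step 3: a carrier of complexity at most $d$.} The set $H=\{h:[1,h]\in V_0\}$ is a subgroup containing $f(B_k)$. Let $\Theta\subset H\backslash T$ be the image of the paths $[1,f(s_j)]$ together with the base vertex. Let $L\le H$ be its fundamental group as a graph of groups. This is a carrier containing $f(B_k)$. Say it has $e$ edges and $v$ free vertices.

Put $M=\Q E\otimes_{\Q H}C_1(T)=\bigoplus_{E/H}C_1(T)$. The edges of $\Theta$ span a subspace of $\D(E)\otimes M$ of dimension $e$. Work modulo the paths $[1,h]$ with $h\in L$. The path from the base vertex to a vertex $x$ of the subtree is then $L$-equivariant in $x$. It vanishes if some $h\ne1$ fixes $x$, since $1-h$ is invertible. So the quotient has dimension at most $v$, and we can find $e-v$ paths $\sigma_i=[1,h_i]$ that are independent in $\D(E)\otimes M$. Their images in $\D(E)\otimes C_1(T)$ lie in $V_0$. It suffices to prove that these images are independent.

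If they are not, clearing denominators gives a $\D(E_0)$-linear relation among the images of finitely many translates $p\sigma_i$. Remove from $\G_n$ the $t$-edges above height $n+c$, and let $\Omega_n$ be the set of components. Sorting the edges of a path in $\G_n$ by component, and mapping them to $T$, defines an $E_0$-equivariant linear map
\[ \pi_n:C_1(T)\to\textstyle\bigoplus_{\Omega_n}C_1(T). \]
It is well defined because the removed edges separate. The vertices $pB$ and $qB$ lie in one component exactly when $J^{-1}[p,q]$ has no $t$-edge above height $n+c$. This holds for all $n$ if $pH=qH$, and otherwise fails for all sufficiently negative $n$.

So there is a map $E/H\to\Omega_n$, and $\pi_n(p\sigma_i)$ is the image of $p\sigma_i\in M$ under the induced map $M\to\bigoplus_{\Omega_n}C_1(T)$. The relation involves finitely many $E_0$-orbits of basis elements of $M$. Since $E_0$ acts freely on the edges of $T$, the induced map is injective on these orbits when $n$ is sufficiently negative. Applying $\pi_n$ shows that the relation holds in $\D(E)\otimes M$, a contradiction.

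Thus there is a carrier of complexity at most $d$, and if none has complexity less than $k$ then Step 2 applies. The last assertion follows from Lemma~\ref{l:carrier}.
\end{proof}

\section{Bounding the rank}\label{s:bound}

\begin{theorem}\label{t:rank}
For each $C$, the elements of the groups $B_r$ with $\scl\le C$ have bounded rank.
\end{theorem}

It suffices to show that an internal $w\in B_r$ with limited $\scl$ has finite rank. Here $r$ may be unlimited, and we may assume that $|w|$ is unlimited. Take $W$ as in Lemma~\ref{l:base}, and put
\[ \omega=[W^\circ]-[(W^{-1})^\circ]. \]
This is an integer-valued current. We will replace $W$ by shorter and shorter words. To pass a cut, we first explain $\omega$ approximately by finitely many lines with real weights, and then use integrality to round the weights.

\subsection{Joints}

A \emph{joint} is a function $\jt xy=[xy]-[x]-[y]$, where $xy$ is concatenation without cancellation. It counts the occurrences that straddle the division between its \emph{arms} $x$ and $y$. The \emph{mass} of a combination of joints is the sum of the absolute values of its coefficients, which are internal rationals. Cutting a filling at its corners gives
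\begin{equation}\label{e:joints}
\omega=P+U_0\quad\text{up to length }|W|.
\end{equation}
Here $U_0$ is a combination of joints of limited mass, and $P$ is a finite combination, with limited coefficients, of the functions $[x]$ for relators $x^{\pm1}$.

\begin{lemma}\label{l:straight}
Suppose that $\sum a_x[x]$ equals a combination of joints of mass $m$. Take copies of each $x$ of total weight $|a_x|$. Then they can be divided into pieces, at points of total weight at most $m$, so that the pieces of the positive words are matched with equal pieces of the negative words.
\end{lemma}

\begin{proof}
Clear denominators, and let $X^\pm$ be the multisets of positive and negative words. Let $Z$ consist of $x$ and $y$ for each positive joint $\jt xy$, and of $xy$ for each negative one. Define $Z'$ with the signs reversed. The functions $[x]$ are linearly independent, so $X^+\sqcup Z=X^-\sqcup Z'$. There is also an evident bijection from the letters of $Z'$ to those of $Z$. Alternating these two bijections carries the letters of $X^+$ bijectively to those of $X^-$. Adjacent letters of $X^+$ can be separated only at a positive joint, and each such joint separates at most one pair. The same holds for $X^-$ and the negative joints.
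\end{proof}

A finite rational combination of words is \emph{null} if it vanishes in $H_1(H;\Q)$ for some internal subgroup $H\le\Phi_r$ of finite rank that contains the words. Null combinations form a vector space containing the joints.

\begin{lemma}\label{l:null}
Let $n$ be unlimited. A finite rational combination $c$ of words of length $O(n)$ whose counting function vanishes up to length $n$ is null.
\end{lemma}

\begin{proof}
The words have $O(n)$ subwords of each length. So for some $j\in[n/2,n)$, only finitely many subwords of length $j$ have two extensions on one side. The graph whose vertices and edges are the subwords of lengths $j$ and $j+1$ is then a union of finitely many arcs. We may suppose that the path spelled by each word of $c$ is a concatenation of whole arcs. Label an edge by its last letter. Each word is then its prefix of length $j$ (or all of it, if shorter) followed by labels of arcs. The arcs cancel in $c$, since $c$ vanishes at length $j+1$. The prefixes cancel, since the signed number of words beginning with $u$ is $c(u)-\sum_ac(au)$. Let $H$ be generated by the prefixes and the labels of arcs.
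\end{proof}

Call $s$ \emph{attainable} if there is a finite combination $c_s$ of words of length $O(s)$, with standard rational coefficients, that equals $\omega$ up to length $s$ and has $c_s-2W$ null. Every $s\ge|W|$ is attainable, because $[W^\circ]=[W^{e+1}]-[W^e]$ up to length $e|W|$. If $s$ is attainable, so is every integer in $[s/2,s]$.

Suppose that $1$ is attainable. Then $2W$ is rationally homologous, in a subgroup $H$ of finite rank, to a finite combination of letters. Enlarge $H$ to contain $\Phi_0$, which is then a free factor of $H$. Since $\scl(w)$ is finite, that combination lies in the span of the relators of $B$. So $W\in H$ gives a preimage of $w$ in some $B_k$ with $k$ finite, as required.

For the rest of this section suppose instead that $1$ is not attainable. The integers bounded by some unattainable integer form a cut $\Lambda$. Every long integer is attainable, and we seek a contradiction.

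\subsection{Approximation by finitely many lines}

Call a combination of joints of limited mass \emph{anchored} if there are finitely many pointed words and a short $b$ with this property: each of its joints divides a subword of one of the pointed words, within $b$ of the base point.

\begin{lemma}\label{l:anchor}
Let $|X|=O(|u|)$. Consider a combination of joints of limited mass, each dividing a subword of $X$ at a short distance from the start of an occurrence of $u$. It equals an anchored combination of at most five times the mass.
\end{lemma}

\begin{proof}
This is clear if $u$ occurs finitely often. Otherwise the least period of $u$ is infinitesimal compared with $|u|$. The occurrences then lie in finitely many maximal subwords with this period, always in the same phase. We may assume that the division point of $\jt xy$ lies in such a subword. Write $x=x_1x_2$ and $y=y_1y_2$, where $x_2y_1$ is the part inside it. Then
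\[ \jt xy=\jt{x_2}{y_1}+\jt{x_1}{x_2y}-\jt{x_1}{x_2}+\jt{x_2y_1}{y_2}-\jt{y_1}{y_2}. \]
The first term is anchored on a fixed periodic word. The others vanish or divide $X$ at an end of one of the maximal subwords.
\end{proof}

For a line $\lambda$, let $\langle\lambda\rangle$ be the joint of its two sides. Near $\Lambda$ it is well defined up to a short error in $\|\cdot\|_n$. If $\nu$ assigns weights to finitely many lines and $\zeta$ is a left or right tail, let $\nu(\zeta)$ be the sum of the weights of the lines with that tail.

\begin{lemma}\label{l:approx}
There are standard $M,\delta>0$, with $(M+1)\delta$ as small as we wish, and weights $\nu$ on finitely many lines, such that $\sum|\nu(\lambda)|\le M$ and
\begin{itemize}
\item[(a)] $\|\omega-\sum\nu(\lambda)\langle\lambda\rangle\|_n\le\delta n$ near $\Lambda$;
\item[(b)] $\sum_\zeta|\nu(\zeta)|\le\delta$, where $\zeta$ runs over left and right tails.
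\end{itemize}
\end{lemma}

\begin{proof}
It is enough to obtain (a) and (b) with $K\delta$ in place of $\delta$, where $K$ denotes absolute constants. Consider the expressions $\omega=P+Z+U$, valid up to some long length, in which $Z$ is anchored and $U$ is any combination of joints. Let $\mu(M)$ be the infimum of $\st(\text{mass}\,U)$ when $Z$ has mass at most $M$. By \eqref{e:joints}, $\mu(0)$ is finite. Put $M_0=200(\mu(0)+2)$. The differences $\mu(jM_0)-\mu((j+1)M_0)$ are summable, and the harmonic series is not. So we can choose $M$ and $\delta<1/2$, with $(M+1)\delta$ as small as we wish, such that $\mu(M)-\mu(M+M_0)<\delta$.

Choose an expression within $\delta$ of $\mu(M)$. By (O2), after moving mass less than $\delta$ from $Z$ to $U$, each arm in $Z$ has length at most a short $b$ or at least a long $s_0$. We use the same $b$ in the definition of anchoring. Let $m$ be the mass of $U$. Then:
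\begin{itemize}
\item[$(*)$] In any expression whose anchored part has mass at most $M+M_0$, the other part has mass at least $m-4\delta$.
\end{itemize}
Let $\nu(\lambda)$ be the total coefficient in $Z$ of the joints that have two long arms and represent $\lambda$. Put $\psi=\omega-P-Z$. For (a) it suffices to bound $\|\psi\|_n$.

\emph{Arcs and pieces.} Fix $s$ near $\Lambda$. Since $2s$ is attainable, and long arms can be truncated, we have $\psi=\sum a_x[x]$ up to length $2s$. Here $\sum|a_x|$ is limited, and each $x$ is a subword of one of finitely many words $X_i$ of length $O(s)$, starting a short distance from the beginning of $X_i$. Write $x(p,q)$ for the part of $x$ from position $p$ to position $q$, stopping if $x$ ends. Define
\[ \pi_s[x]=\frac1s\sum_{i=1}^s[x(0,i)]+\frac1s\sum_{p\ge1}[x(p,p+s)]. \]
This is the average result of cutting $x$ at every $s$th position. It multiplies the value on a word of length $n$ by $\max(0,1-(n-1)/s)$, and it sends a joint to an average of joints. So $\pi_s\psi=\pi_sU$ is a combination of joints of mass at most $m$.

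Call the words in $\sum a_x\pi_s[x]$ \emph{arcs}, of the first or second kind according to the sum they come from. The net coefficient of a word as an arc of the first kind is determined by the function
\[\partial\psi(u)=\psi(u)-\sum_a\psi(au).\]
It can therefore also be computed from $U$. After collecting equal terms, the arcs of the first kind have weight at most $3m$.

Divide the arcs into matched pieces by Lemma~\ref{l:straight}. The noninitial pieces have weight at most $m$. Let $\U$ be the set of subwords of length $\lfloor s/4\rfloor$ of the pointed words of $Z$ that start within $2b$ of the base point. Call an arc or a piece \emph{marked} if it begins with a word of $\U$. Choose $\eta>0$ small but not infinitesimal, with $\eta s$ an integer. Call a piece \emph{big} if it has length at least $\eta s$, and \emph{small} otherwise. Below, $o(1)$ denotes a quantity whose standard part tends to $0$ with $\eta$.

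\emph{Claim 1: the marked noninitial pieces have weight at most $4\delta+o(1)$.}

The pieces cancel, so $\pi_s\psi$ is a signed sum of joints, one between each noninitial piece and the part of its arc before it. By Lemma~\ref{l:anchor}, the joints of marked pieces can be added to $Z$. Up to length $\eta s$ we have $\psi-\pi_s\psi=\eta(U-\pi_{\eta s}U)$, which has mass at most $2\eta m$. Now apply $(*)$.

Call a big noninitial piece \emph{extra} if its arc is marked or contains an earlier big piece.

\emph{Claim 2: the extra pieces have weight at most $4\delta+o(1)$.}

For a piece $y=x(p,q)$ we have $[x(0,q)]-[x(0,p)]=[y]+\jt{x(0,p)}y$. Sum over the pieces, with their signed weights. The left side telescopes and the terms $[y]$ cancel, so up to length $s$
\begin{equation}\label{e:context}
\psi=\sum_y\pm\jt{x(0,p)}{y}.
\end{equation}

First consider the small initial pieces. In an arc of the first kind the joint vanishes. In a marked arc it can be anchored by Lemma~\ref{l:anchor}; such arcs are divided, so they have weight at most $m$. In any other arc that has a big piece, charge the joint to the first big piece, which is noninitial and not extra. The arcs of the second kind with no big piece have weight $o(1)$, since each has length less than $\sqrt\eta s$ or has at least $1/\sqrt\eta$ pieces. So the unanchored joints of all the small pieces have mass at most $m+o(1)$ minus the weight of the extra pieces.

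It remains to anchor the joints of the big pieces. Take two matched copies of a big piece $y$, preceded in their words $x,x'$ by $zu$ and $z'u$, with $u$ as long as possible. Their contribution to \eqref{e:context} is, up to sign,
\begin{equation}\label{e:pair}
\jt z{uy}-\jt zu-\jt{z'}{uy}+\jt{z'}u .
\end{equation}
As in Lemma~\ref{l:null}, choose $j\in[\eta s/2,\eta s]$ so that only finitely many subwords $u_0$ of the $X_i$ of length $j$ have two left extensions. Either $uy$ begins with some $u_0$, or it is a prefix of $x$ or $x'$. In both cases Lemma~\ref{l:anchor} applies to \eqref{e:pair}.

To control the mass, work only up to a length $s'$ that is a very small standard fraction of $s$. Then \eqref{e:pair} vanishes unless $|u|<s'$. Pairs involving a noninitial piece or an arc of the first kind have weight at most $4m$. In any other pair, both pieces begin arcs of the second kind. By Fine--Wilf, at most one left extension of $u_0$ has a period at most $j/2$, and the other extensions occur finitely often in the $X_i$. So one of the two arcs begins within $2s'$ of one of finitely many points. These pairs have weight $O(s'/s)$, which we can make less than $1$. Altogether we add mass at most $5m+20(4m+1)\le M_0$ to $Z$, and $(*)$ proves the claim.

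\emph{Proof of (a).} Let $s/4\le n\le s/2$. Then $\|\psi\|_n\le2\|\pi_s\psi\|_n$, and $\|\pi_s\psi\|_n$ is at most the weighted number of subwords of arcs, of length $n$, that lie in no single piece. Such a subword lies in an arc with an extra piece, or has its first or last letter in a small piece. So $\|\psi\|_n\le K\delta n$ if $\eta$ is small enough.

\emph{Proof of (b).} By symmetry we need only treat right tails. Choose $n\in[s/4,s/2]$ so that the arcs with length in $[n,n+\sqrt\eta s]$ have weight $o(1)$. Let $\U_\zeta$ be the set of words of length $n$ that start within $2b$ of the base point of a pointed word with right tail $\zeta$. These sets are disjoint. The function $\partial[x]$ is the indicator of the prefixes of $x$. So $\partial\psi$ sums to $\nu(\zeta)$ over $\U_\zeta$, as joints with a short arm contribute zero. At length $n$ we have $\partial\pi_s\psi=(1-n/s)\partial\psi+\psi/s$. By (a), it therefore suffices to bound $\sum_\zeta|\partial\pi_s\psi(\U_\zeta)|$.

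Now $\partial\pi_s\psi(\U_\zeta)$ is the signed weight of the arcs that begin with a word of $\U_\zeta$. The corresponding signed weight of pieces is zero. The difference comes from marked noninitial pieces, and from marked arcs of length at least $n$ whose initial piece is shorter than $n$. Apart from weight $o(1)$, such an arc has length greater than $n+\sqrt\eta s$, and its small pieces have total length less than $\sqrt\eta s$. It then has an extra piece. The two claims complete the proof.
\end{proof}

\subsection{Rounding}

The count in the next proof is a weighted relative of the length count for independent generators in the Rips machine; compare \cite{Gab}.

\begin{lemma}\label{l:round}
There are limited weights $\nu'\in\frac12\Z$ on finitely many lines, with $\nu'(\zeta)=0$ for every tail, such that $\|\omega-\sum\nu'(\lambda)\langle\lambda\rangle\|_n\le n/1000$ near $\Lambda$.
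\end{lemma}

\begin{proof}
Take $\nu$ from Lemma~\ref{l:approx}. Let $\{t\}$ be the distance from $t$ to $\Z$, and put $|t|_*=\min(\{t\},1/10)$. For a list of numbers $t_i$ with an integer \emph{target} $I$, define
\[ A=\sum|t_i|_*,\qquad \alpha=\max|t_i|_*,\qquad e=\Bigl|\sum t_i-I\Bigr|,\qquad d=A-2\alpha+e. \]
The triangle inequality gives $d\ge0$.

To a tail $\zeta$ attach the list of weights of its lines, with target $0$. Fix a large short $b$, and call an occurrence of a word in one of the lines \emph{central} if it meets the $b$-neighborhood of the base point. To a word $u$ attach the list with one entry $\nu(\lambda)$ for each central occurrence in each $\lambda$, with target $\omega(u)$. Put $A_0=\sum|\nu(\lambda)|_*$. For $n$ near $\Lambda$,
\[ \frac1n\sum_{|u|=n}A(u)\approx A_0,\qquad \sum_{|u|=n}e(u)\le2\delta n. \]

A central occurrence stays central when extended to the right, so every $u$ has an extension with $\alpha(ua)\ge\alpha(u)$. Draw the lines with left tail $\zeta$ as a tree, as in \S\ref{s:rays}. Suppose that $u$ ends at a branch point, and that the largest value of $|\nu|_*$ beyond the letter $a$ is $\alpha_a$. Then
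\[\sum_a\alpha(ua)-\alpha(u)\ge\sum_a\alpha_a-\max_a\alpha_a.\]
Summed over the branch points, the right side is $A(\zeta)-\alpha(\zeta)$. From a short length on, distinct branch points give distinct words $u$. Summing over lengths and over left tails, we get, up to an infinitesimal,
\[ \frac1n\sum_{|u|=n}\alpha(u)\ \ge\ \sum_\zeta\bigl(A(\zeta)-\alpha(\zeta)\bigr)=\frac{A_0}2+\frac12\sum_\zeta\bigl(d(\zeta)-e(\zeta)\bigr). \]
Combining these estimates with (b) gives
\begin{equation}\label{e:slack}
\frac1n\sum_{|u|=n}d(u)+\sum_\zeta d(\zeta)\le4\delta .
\end{equation}
The same holds for right tails.

Choose $\theta$ uniformly in $[1/5,3/10]$. Let $r_\theta(t)$ be the nearest integer to $t$ if $\{t\}<\theta$, and the nearest element of $\frac12+\Z$ otherwise. Then $|r_\theta(t)-t|\le3|t|_*$. We claim that for every list
\begin{equation}\label{e:round}
\mathbb E\,\Bigl|\sum r_\theta(t_i)-I\Bigr|\le K(d+e).
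\end{equation}
The error is always at most $3A+e\le3d+e+3/5$, so assume $d+e<1/10$. Order the list by decreasing $\{t_i\}$.

If $\{t_2\}<1/10$, then both $\{t_1\}$ and $\sum_{i\ge2}\{t_i\}$ are at most $1/10+d$. Every entry rounds to an integer, and the error is an integer less than $1$. If $\{t_2\}\ge1/10$, then $\sum_{i\ge3}\{t_i\}\le d$ and $\{t_1+t_2\}\le d$. Except with probability at most $10d$, the numbers $\{t_1\}$ and $\{t_2\}$ lie on the same side of $\theta$, and again the error is an integer less than $1$. This proves \eqref{e:round}.

At most $5M$ lines have $\{\nu(\lambda)\}\ge1/5$. So $r_\theta\circ\nu$ equals a fixed $\nu'$ with probability at least $1/(5M+1)$. By \eqref{e:slack} and \eqref{e:round}, this $\nu'$ satisfies (a) and (b) with $K(M+1)\delta$ in place of $\delta$. Make this less than $1/1000$. The half-integers $\nu'(\zeta)$ then vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rank}]
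Choose a representative of each tail, far enough out that every line has the form $\rho u\rho'$ with $u$ short and $\rho,\rho'$ among the representatives. Let $\rho_s,\rho'_s$ be the $s$ letters next to $u$, and put $c'_s=\sum\nu'(\lambda)[\rho_su\rho'_s]$. Since the sums $\nu'(\zeta)$ vanish, $c'_s$ is a current up to length $s$. For the same reason, if $s\le n$ then $c'_n-c'_s$ is null and vanishes up to length $s$.

By Lemmas~\ref{l:round} and~\ref{l:current} there is a long $n$ such that, up to length $n$,
\[ \omega=c'_n+\tfrac12\sum n_v[v^\circ], \]
with $\sum|n_v||v|$ short. Only finitely many $v$ occur. Indeed, each is the period of a subword of length $n$ in one of the finitely many words of $c_n$ and $c'_n$, and these words have length $O(n)$.

For $s\le n$, let $c''_s$ be $c'_s$ plus the terms $\pm\frac12([v^{e+|n_v|}]-[v^e])$, with $e=\lceil s/|v|\rceil$ and the sign of $n_v$. It equals $\omega$ up to length $s$. The combination $c''_s-c''_n$ is null, and so is $c''_n-c_n$ by Lemma~\ref{l:null}. The words of $c''_s$ have length $O(s)$ once $s$ exceeds a certain short number. So every integer above that short number is attainable, contrary to the definition of $\Lambda$.
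\end{proof}

\section{Tight words}\label{s:tight}

\subsection{Passing to a tight word}

Let $W$ represent $w\in B_k$. An \emph{$\ell$-marking} $D$ consists of $\ell$ disjoint nonempty sets of edges of the circle $W$, the edges in each set being labeled by a single generator. Replace that generator by a new free letter on each set. This gives an element $w_D\in B_{k+\ell}$ that maps to $w$.

\begin{definition}
An internal $w\in B_k$, with $k$ finite, $\scl(w)$ limited and $|w|$ unlimited, is \emph{tight} if there are standard $\ell$ and $\epsilon_0>0$ such that $\scl(w_D)>\scl(w)+\epsilon_0$ for every $\ell$-marking $D$.
\end{definition}

\begin{proposition}\label{p:tight}
Every internal $w$ with limited $\scl$ has a preimage $w'\in B_k$, with $k$ finite and $\scl(w')\approx\scl(w)$, that is tight or has limited length.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:rank}, the preimages of $w$ whose $\scl$ is infinitely close to $\scl(w)$ have a largest rank $k$, and it is finite. Take one of rank $k$, and let $w'$ be a shortest preimage of it in $B_k$. By Proposition~\ref{p:isom}, $\scl(w')\approx\scl(w)$. Rename $w'$ as $w$, and suppose that $|w|$ is unlimited. Let $\ell$ be a large standard number. The minimum of $\scl(w_D)$ over $\ell$-markings is attained, so it suffices to rule out $\scl(w_D)\approx\scl(w)$.

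In that case $w_D$ has rank at most $k$. So a conjugate of it has finite $\scl$ in the image of some $B_k$, and this image lies in a carrier $L$ of complexity at most $k$. Suppressing the bivalent free vertices of its graph $\Theta$ leaves at most $3k$ edges. Since $W$ lifts to an embedded line, none of the new letters cancel. So the marked word traces a reduced loop in $\Theta$ through at least $\ell$ distinct edges. This is impossible if $k=0$. Otherwise the loop runs $q\ge1$ times along some arc $\alpha$ that has at least $\ell/3k$ edges, and whose interior vertices are free and bivalent.

Define a map $L\to B_{k+1}$ by reading $\alpha$ as the single letter $t_{k+1}$ and forgetting the marking elsewhere. The image $w''$ of $w_D$ is a preimage of $w$ of rank at most $k$. It is obtained from $W$ by replacing $q$ disjoint subwords, each of length at least $\ell/3k$, by single letters. Since $W$ is a quasigeodesic in a hyperbolic group, there is a constant $K$ independent of $\ell$ with
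\[ |w''|\le|w|-q(\ell/K-K)<|w|. \]
By Proposition~\ref{p:isom} and Lemma~\ref{l:carrier}, $w''$ has a preimage in $B_k$ that is no longer. This contradicts the choice of $w$.
\end{proof}

For the rest of this section $w$ is tight, and its filling is fixed. If $W=v^e$ with $e\ge2$ maximal, then $\omega(v^2)=e$, while each joint takes a value at most $2$ on $v^2$. So $e$ is limited, by \eqref{e:joints}.

\subsection{Rauzy graphs}

Call a word \emph{legal} if it occurs in a power of $W$ or $W^{-1}$. Call it \emph{special} if it has more than one legal extension by a letter on the right. The \emph{Rauzy graph} $\Gamma_n$ is the quotient of the circle $W$ that identifies points whose labeled $n$-neighborhoods are isomorphic. Its vertices and edges are the legal words of lengths $2n$ and $2n+1$, up to inversion. A legal word of length $2n+l$ spells a \emph{legal path} of length $l$. There are projections $\Gamma_n\to\Gamma_m$ for $m\le n$. We let $\Gamma_0$ be the rose of $\Phi_k$.

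\begin{lemma}\label{l:linear}
There is a standard $K$ such that $\Gamma_n$ has at most $Kn$ edges for all $n\ge1$.
\end{lemma}

\begin{proof}
Call a pair of letters of the filling \emph{mismatched} if its two letters do not lie over a common edge of $\Gamma_n$. Such a pair meets a relator circle or lies within $n$ of an end of an edge of $Y$. So the mismatched pairs have weight $O(n)$. If $\Gamma_n$ has more than $Kn$ edges, with $K$ large, then some $\ell$ of them meet mismatched pairs of total weight less than $\min(1,\epsilon_0/10)$.

Mark $W$ by the preimages of these $\ell$ edges. The exponent sum of each new letter is an integer of absolute value less than $1$, so it is zero. We can therefore pair the affected letters again, in a way that respects the marking. This takes at most one exchange of partners for each affected pair, and an exchange alters $\chi^-(\hat S)$ by at most $4$. So $\scl(w_D)<\scl(w)+\epsilon_0$, a contradiction.
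\end{proof}

The number of legal words is nondecreasing in the length, and twice $-\chi(\Gamma_n)$ is its increase from length $2n$ to length $2n+1$. So there is a standard bound such that every interval $[n,2n]$ contains an $m$ for which the rank of $\Gamma_m$ is at most this bound. Call such $m$ \emph{good}.

A legal word of length $2n+1$ with least period $|v|\le n$ may lie on a closed legal path labeled $v$. We call these closed paths the \emph{circles} of $\Gamma_n$. By Fine--Wilf they are embedded and disjoint. The \emph{size} of a path is the least number of subpaths into which it divides, each lying in a circle or in an arc with bivalent interior vertices. At good scales we have two facts, with a standard constant $K$.

\begin{itemize}
\item[(S1)] A legal path of length $l$ has size at most $K(1+l/n)$. This is because a legal path that repeats an oriented edge within $n$ steps is running around a circle.
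\item[(S2)] A null-homologous family of loops of total size $l$ bounds a surface with $-\chi^-\le Kl$. To see this, use bands to pair off opposite crossings of the arcs outside the circles. The remaining loops are trivial or lie in circles, with total degree zero on each circle, so they bound planar surfaces.
\end{itemize}

\subsection{The junction graph}

Fix a cut $\Lambda$ for which $|W|$ is long. A ray is \emph{special} if it has a special representative. There are finitely many special rays. Indeed, from a short length on, each adds at least one to the growth of the number of legal words, and Lemma~\ref{l:linear} applies.

Call a legal line \emph{special} if it or its inverse has a special ray ending at a short distance from the base point. There are finitely many special lines. To see this, note that the legal continuations of a special ray branch only at special rays. A special ray can recur along a line only while the line is following a short period, and shifting by that period does not change the line. Since $W$ has no short period, every legal line with a short period is special.

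The \emph{junction graph} $J$ has a vertex for each left tail of a special line. It has an edge for each pair $\lambda^{\pm1}$ of special lines, joining their left tails. It also has a \emph{period loop} at each periodic tail. Choose a ray $\rho$ for each vertex, far enough out that each special line is $\rho u\rho'^{-1}$ with $u$ short. Choose a long $\sigma$ such that these words are legal with $|\rho|=|\rho'|=4\sigma$, and the periodic rays are periodic over this length.

For $n\le2\sigma$ define $\iota_n:J\to\Gamma_n$ as follows. The vertex $\rho$ goes to its suffix $\rho_{2n}$ of length $2n$. The edge $\rho u\rho'^{-1}$ goes to the path spelled by $\rho_{2n}u\rho_{2n}'^{-1}$. A period loop with period $v$ goes to the path spelled by $\rho_{2n}v$. These maps commute with the projections up to homotopy, by sliding the vertices along their rays.

For long $n$, let $S(n)\subset\hat S$ be the union of a collar of $\partial\hat S$ and the strips of those edges of $Y$ that are longer than $2n$. The midpoints of the two sides of such an edge have the same image in $\Gamma_n$. So $S(n)$ maps to $\Gamma_n$, compatibly with the projections. Let $C_n$ be its inner boundary, oriented so that it is homologous in $\Gamma_n$ to $NW$.

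\begin{lemma}\label{l:cut}
Let $\epsilon>0$ be standard. After replacing the filling by finitely many copies, the following holds for all good $n$ near $\Lambda$. There are a family $j$ of loops in $J$ and a cobordism $T$ in $\Gamma_n$ from $C_n$ to $\iota_nj$, with $-\chi^-(T)\le\epsilon N$. The weighted length of $j$ is short, and its weighted number of crossings of edges other than period loops is limited.
\end{lemma}

\begin{proof}
Fix a small standard $\theta$. The constants $K$ below are standard and independent of $\theta$ and $n$.

\emph{Regular ends.} Apply (O2) to the following quantities attached to an end of an edge of $Y$: the length of the edge; the distance for which its two sides continue to agree beyond the end; and, for each period loop $v$ and each side, the distance for which that side has period $|v|$ beyond the point of disagreement.

Suppose that the edge is long and the disagreement comes after a short distance. Then the ray ending there is special, and both sides follow special lines. The position on such a line is determined by the ray, unless the ray is periodic. In that case either the line is periodic, or the third quantity bounds the position. So by (O1) there are a short $\beta$ and a long $\tau$ such that, apart from weight $\theta$, every end of an edge longer than $\beta$ is \emph{regular}. This means that the edge is longer than $\tau$, and that one of the following holds:
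\begin{itemize}
\item[(i)] the two sides agree for distance $\tau$ beyond the end;
\item[(ii)] on each side, the corner has the same $\tau$-neighborhood as a point within $\beta$ of the base point of a special line.
\end{itemize}

\emph{Strings.} Let $n$ be long with $10n\le\min(\tau,\sigma,|W|)$. Let $C_n$ cross each strip at distance $n$ from its end. Then $C_n$ is a concatenation of legal \emph{segments}. There is one for each maximal run of sides of length at most $2n$ on $\partial\hat S$, possibly empty, extended by $n$ in both directions. (A boundary component with no longer side counts as one closed segment.) Call a segment regular if its run lies between two regular ends, and has at most $1/\theta$ sides, all of length at most $\beta$. The other segments have weight at most $K\theta$ and weighted length at most $K\theta n$.

Discard regular segments of weight $K\theta$, so that the rest form arcs and closed curves of at most $1/\theta$ segments each. Call these \emph{strings}. The choice of strings does not depend on $n$.

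If (i) holds at every turn inside a string, then the string moves back and forth along a single word. An arc of this kind is homotopic to a legal path of length at most $3n$, and we discard it too. A closed curve of this kind is null-homotopic, or has a short displacement that is a period. In either case it comes from $J$.

In any other string, (ii) holds at some turn. Passing from one segment to the next, we see that every segment runs along a special line, with its run at a short distance from the base point. Consecutive segments share a ray, so the lines have the same tail there. Their copies of the representative $\rho$ coincide, or differ by a short multiple of its period. So after moving its endpoints a short distance, the string is homotopic to the image of a path in $J$. This path has one line edge for each segment, and a short number of period loops.

Close up each open path by a path of bounded length in $J$. Let $z$ be the sum of all the resulting loops, with the period loops omitted, divided by $N$. It is a real $1$-cycle in $J$ with limited coefficients. As $1$-chains in $\Gamma_n$, with the $\ell^1$ norm,
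\[ \|W-\iota_nz\|\le K\theta n\quad\text{near }\Lambda. \]

\emph{Correcting the homology class.} Fix a small standard $\eta$. By Dirichlet's theorem there are an integer $1\le q\le Q$ and an integral cycle $z'$ with $\|qz-z'\|\le\eta$, where $Q$ depends only on $\eta$ and $J$. Choose $\eta$ first and then $\theta$, so that
\[ \|qW-\iota_nz'\|\le K(Q\theta+\eta)n\le n/1000\quad\text{near }\Lambda. \]
An integral cycle of $\Gamma_n$ gives an integer-valued current up to length $2n+1$, compatibly with the projections. By Lemma~\ref{l:current}, near $\Lambda$ the cycle $qW-\iota_nz'$ is a combination of circles of short total length. These circles are images of period loops.

Take $q$ copies of the filling, so that $q$ divides $N$. Let $j$ consist of the loops already found, loops of total length at most $\eta N$ representing $Nz'/q-Nz$, and one power of each period loop. Choose these powers so that $\iota_nj$ is homologous to $C_n$.

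To build $T$, use annuli for the closed strings, and one band to split off the loop belonging to each open string. The curves left over, together with the added loops reversed, form a null-homologous family. By (S1) it has size at most $K(\theta+\eta)N$. Fill it using (S2).
\end{proof}

We discard any components of $T$ that miss $C_n$. Cutting $\hat S$ along $C_n$ and inserting two copies of $T$, glued along $\iota_nj$, then creates no closed components. It raises $-\chi$ by at most $2\epsilon N$.

The next lemma says that nothing is gained by choosing $n$ very near $\Lambda$. It is the reason that a single group works for every $\epsilon$ in \S\ref{s:proof}.

\begin{lemma}\label{l:factor}
After decreasing $\sigma$, the following holds for all long $n\le m\le\sigma$. The projection $\Gamma_{2m}\to\Gamma_m$ factors up to homotopy through the projection $\Gamma_{2m}\to\Gamma_n$.
\end{lemma}

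\begin{proof}
Apply Lemma~\ref{l:cut} with $\epsilon=\epsilon_0/2$ at a scale $n_0$. For each vertex $\rho$ of $J$ and each $1\le i\le n_0$, declare equivalent the $i$th edges of the paths $\iota_{n_0}(\lambda)$ of all the lines leaving $\rho$. Let $\deg\rho$ be the number of these lines, and put $\kappa=\sum_\rho(\deg\rho-1)$. For each $i$ we have made at most $\kappa$ identifications. Equivalent edges of $\Gamma_{n_0}$ carry the same generator.

We claim that the number of equivalence classes is short. Only a short number of classes contain an edge of a period loop, or one of the $|u|$ middle edges of a line $\rho u\rho'^{-1}$. Suppose that there are $\ell$ other classes, and give each a new letter. This defines a marking $D$, and a map from $\Gamma_{n_0}$ to the rose of $\Phi_{k+\ell}$. Under this map the line reads $\tilde\rho u\tilde\rho'^{-1}$, where the word $\tilde\rho$ depends only on the vertex $\rho$. At a periodic vertex no letter is changed, because the periodic line leaves it. So the new map on $J$ is homotopic to the old one. Insert the two copies of $T$ along $C_{n_0}$, and use the new map on the outer side and the old map on the inner side. This gives $\scl(w_D)<\scl(w)+\epsilon_0$, contrary to tightness. The claim follows.

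For long $m\le n_0/4$, factor $\Gamma_{n_0}\to\Gamma_m$ as a sequence of Stallings folds \cite{Sta} followed by an immersion $\Delta_m\to\Gamma_m$. The identifications with $i\le n_0-m$ hold in $\Delta_m$, since those paths have a common start and the same image. By the claim, $\Delta_m$ has at most $\kappa m$ edges plus a short number.

On the other hand, the trees of \S\ref{s:rays} show that the number of legal words grows by at least $\kappa$ at each length, from a short length up to $4\sigma$. So $\Gamma_m$ has at least $\kappa m$ edges minus a short number. The immersion is onto. Hence only a short number $d$ of edges of $\Gamma_m$ have more than one preimage in $\Delta_m$. Call these edges \emph{multiple}.

No edge on a short circle is multiple. Indeed, take a point of $W$ over such an edge, and follow $W$ until it leaves the circle. It leaves along a special line $\lambda$, and the next $d+1$ edges of $\Gamma_m$ are distinct, so one of them is not multiple. There the images in $\Delta_m$ of $W$ and of $\iota_{n_0}(\lambda)$ meet. Since $\Delta_m\to\Gamma_m$ is an immersion, we can trace both paths backward together. So our point maps into the image of the period loop, which maps bijectively to the circle.

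A long legal path in $\Gamma_m$ that uses at most $d$ edges must meet a short circle in an edge. So every long legal path contains an edge that is not multiple. Two points of $W$ with the same image in $\Gamma_{2m}$ begin paths of length $m$ with the same image in $\Gamma_m$. In $\Delta_m$ these paths meet, and therefore coincide. This gives a map $\Gamma_{2m}\to\Delta_m$, compatible with the maps from $W$.

The maps $\Delta_m\to\Delta_{m'}$ for $m'\le m$ are onto on $\pi_1$, and the ranks are finite. So near $\Lambda$ the rank is constant and these maps are homotopy equivalences. The required factorization is
\[ \Gamma_{2m}\to\Gamma_n\to\Delta_{\lfloor n/2\rfloor}\simeq\Delta_m\to\Gamma_m.\qedhere \]
\end{proof}

\section{The Well-Ordering Theorem}\label{s:proof}

\begin{proposition}\label{p:limit}
Let $w\in B_r$ be internal, with limited $\scl$. Then $w$ is the image, under a homomorphism, of an element $g$ of a standard finitely presented group $L$ with $\scl_L(g)\le\st(\scl(w))$.
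\end{proposition}

By Proposition~\ref{p:tight} we may assume that $w$ is tight, since an element of limited length in $B_k$ is standard. We first find a presentation that is finite except for some unlimited exponents, and then turn those exponents into generators.

\subsection{Finitely many scales}

For each cut $\Lambda$ for which $|W|$ is long, take $J$ and $\sigma$ from \S\ref{s:tight}. Choose a short $b$ bounding the lengths of the middle words $u$ and of the periods $v$. Enlarge $b$ so that each period loop is of one of two types. Either $|v|/b$ is infinitesimal, and we call the loop \emph{deep}, or every short number is $O(|v|)$. In the second case the family $j$ of Lemma~\ref{l:cut} crosses the loop $O(N)$ times. Indeed, the construction of $j$ bounds $|v|$ times the weighted number of crossings by a short number.

Put $b_0=|W|$. We claim that there is a finite sequence of cuts $\Lambda_1\supsetneq\dots\supsetneq\Lambda_p$, with data $J_i,\sigma_i,b_i$, such that
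\[ b_{i-1}\notin\Lambda_i,\qquad b_{i-1}=O(\sigma_i),\qquad b_p\text{ is limited}. \]
Say that $s$ is \emph{reached} if some finite sequence, possibly empty, has the first two properties and $b_p=O(s)$. If $1$ is not reached, the integers that are not reached form a cut $\Lambda$. Its $\sigma$ is reached by some sequence. Appending $\Lambda$ to that sequence reaches its $b$, a contradiction. This proves the claim.

Choose good scales $m_i\le\min(\sigma_i,b_{i-1})$ with $b_{i-1}=O(m_i)$, and put $m_{p+1}=0$. We have maps
\[ W\to\Gamma_{m_1}\leftarrow J_1\to\Gamma_{m_2}\leftarrow J_2\to\cdots\leftarrow J_p\to\Gamma_0 . \]
By (S1), the images of $W$ and of the edges of the $J_i$ have finite size. Each deep loop maps to a circle on both sides.

Form a graph $\Xi$ from the disjoint union of the $\Gamma_{m_i}$, for $1\le i\le p+1$, by identifying circles with the same label. Join the two images of each vertex $\rho$ of $J_i$ by a path labeled by the appropriate part of $\rho$. If $\rho$ has a deep loop, use the path in the common circle; otherwise add a new arc. Each edge of $J_i$ other than a deep loop now determines a quadrilateral loop in $\Xi$, whose label is trivial in $\Phi_k$. Let $r_1,\dots,r_l$ be these loops together with the relators of $B$ in $\Gamma_0$. None of these objects depends on a choice of $\epsilon$.

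\begin{lemma}\label{l:model}
For each standard $\epsilon>0$ there is a surface $S'$ in $\Xi$ whose boundary consists of a cover of $W$ of some degree $N$ and $O(N)$ copies of the $r_i^{\pm1}$. The surface $\hat S'$ obtained by capping these copies has no closed components, and $-\chi(\hat S')/2N\le\scl(w)+\epsilon$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cut} at each $\Lambda_i$, with error $\epsilon/2p$ and a scale $n_i\le m_i$. Insert two copies of each cobordism. The resulting surface is divided along the families $j_i$ into parts. For $i\le p$ the $i$th part maps to $\Gamma_{n_i}$, and is bounded by the images of $j_{i-1}$ (or the cover of $W$) and of $j_i$. The last part, with its relator discs removed, maps to $\Gamma_0$.

The boundary maps of the $i$th part factor up to homotopy through $\Gamma_{2m_i}$. By Lemma~\ref{l:factor} we can therefore map this part to $\Gamma_{m_i}$, with boundary $\iota_{m_i}j_{i-1}$ and $\iota_{m_i}j_i$. Join consecutive parts by annuli. These map to $\Xi$ once we remove a disc for each crossing by $j_i$ of an edge that is not a deep loop.
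\end{proof}

\subsection{Opening the circles to tori}

The following argument extends the idea of the surgery theorem of \cite{Sails}.

\begin{proof}[Proof of Proposition~\ref{p:limit}]
The graph $\Xi$ is homotopy equivalent to a rose with finitely many petals $x_i$ and $y_j$, where the $y_j$ correspond to the circles. Let $v_j$ be the label of the $j$th circle, numbered so that $|v_1|\ge|v_2|\ge\cdots$. The loops $W$ and $r_i$ are words with finitely many syllables $x_i^{\pm1}$ and $y_j^n$, where the $n$ are internal integers.

Let $A$ be the subgroup of the internal integers generated by $1$ and these exponents. It is a standard free abelian group of finite rank. Let $\Psi$ be the free product of the free group on the $x_i$ and one copy $A_j$ of $A$ for each $j$. Reading $y_j^n$ as $n\in A_j$, we regard $W$ and the $r_i$ as elements of $\Psi$. Put
\[ L=\Psi/\langle\!\langle r_1,\dots,r_l\rangle\!\rangle, \]
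and let $g$ be the image of $W$. The labels define a homomorphism $\Psi\to\Phi_k$. It induces a homomorphism $L\to B_k$ taking $g$ to a conjugate of $w$.

Take $S'$ from Lemma~\ref{l:model}. Attach each petal $y_j$ by a stem, and cut $S'$ along the preimages of the midpoints of the stems. Let $P_j$ be the part lying over $y_j$. Its boundary contains $O(N)$ syllables. Adding their exponents assigns to each component of $P_j$ a class in the ultrapower ${}^*\!A=A\otimes{}^*\Z$. This class lies in the kernel of the evaluation map ${}^*\!A\to{}^*\Z$, since the component maps to a circle.

If a component has finitely many syllables, its class lies in $A$, where evaluation is injective. So a component with nonzero class has unlimitedly many syllables. The number of such components is therefore infinitesimal compared with $N$.

We claim that the total class $z_j$ of $P_j$ vanishes. Let $h_j$ count the occurrences of $v_j^2$, minus those of $v_j^{-2}$, in a reduced word. This counting quasimorphism \cite{Brooks} has limited defect, so it defines a homomorphism $\bar h_j:\Psi\to{}^*\Z/\Z$. It kills the $r_i$, whose labels are standard. It kills $W$ by \eqref{e:joints}, since each joint takes a value at most $2$ on $v_j^2$. By Fine--Wilf it kills $A_i$ for $i>j$, and on $A_j$ it is reduction modulo $\Z$.

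The class of $\partial S'$ in $H_1(\Psi)\otimes{}^*\Z$ is $\sum z_j$. It is a combination of $W$ and the $r_i$, so every $\bar h_j\otimes1$ kills it. Suppose inductively that $z_i=0$ for $i<j$. Since ${}^*\Z$ is torsion-free, we get $z_j\in\Z\otimes{}^*\Z$. Evaluation is injective on this subgroup, so $z_j=0$. This proves the claim.

For each $j$, connect the components of $P_j$ with nonzero class by tubes. This changes $\chi/N$ infinitesimally. Now every component has class zero, so it maps to the torus with fundamental group $A_j$, with the prescribed boundary values. We obtain an internal surface for the standard element $g\in L$, with $-\chi^-/2N\le\scl(w)+2\epsilon$. Hence $\scl_L(g)\le\scl(w)+2\epsilon$. The pair $(L,g)$ does not depend on $\epsilon$, so the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Well-Ordering Theorem]
Fix $C$. Enumerate the pairs $(L,g)$ with $L$ finitely presented and $\scl_L(g)\le C$. We claim that finitely many of them suffice to map onto all the elements with $\scl\le C$ in all the groups $B_r$. If not, choose such an element $w_n$ that is not the image of any of the first $n$ pairs. Apply Proposition~\ref{p:limit} to the internal element $(w_n)$. Since $L$ is finitely presented, the resulting homomorphism is represented by homomorphisms taking $g$ to $w_n$, for almost all $n$. This is a contradiction. Composing with the retraction $B\to G_0$ proves (3).

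Suppose that $\scl(w_n)$ decreases strictly to $s$, with $w_n\in B_r$. The same proposition gives $(L,g)$, with $\scl_L(g)\le s$, that maps to almost all the $w_n$. Homomorphisms do not increase $\scl$, so $\scl(w_n)\le s$ for these $n$, which is absurd. Thus the spectrum of $B_r$ is well-ordered. The group $G_0*\langle t_2,\dots,t_m\rangle$ is a retract of $B_{m-1}$, and torsion elements have $\scl$ zero. So Lemma~\ref{l:index} gives (1).

For (2), apply the claim to finitely many bounds, spaced less than $\epsilon/4$ apart, up to $m^2C+m$. Choose a surface within $\epsilon/4$ of optimal for each pair in these finite lists. By Lemma~\ref{l:index}, every $g\in G$ of infinite order with $\scl(g)\le C$ then has a surface of bounded degree and bounded genus, with $-\chi^-/2N\le\scl(g)+\epsilon/2$. There are finitely many topological types of such surfaces, with their boundary degrees. For each type, taking covers and joining boundary components, as in \cite[\S2.1]{Cal}, gives an $n$ with $\cl(g^n)/n\le-\chi^-/2N+\epsilon/2$. The inequality persists for multiples of $n$. Take a common multiple of these numbers and of the orders of the torsion elements of $G$.
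\end{proof}

The cubulation was used only to obtain stable cylinders and a virtual embedding in a right-angled Artin group. The embedding enters through residual finiteness and through Proposition~\ref{p:isom}.

\begin{question}
Is the spectrum of every hyperbolic group well-ordered?
\end{question}

Our argument is not effective, and gives no estimate for the width of any gap.

\begin{question}
What is the order type of the spectrum of a closed hyperbolic $3$-manifold group? Does it depend on the manifold?
\end{question}

\end{document}
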